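\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\K}{{\mathcal K}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\J}{{\mathbf J}}
\newcommand{\PP}{{\mathsf P}}
\newcommand{\sm}{\setminus}
\newcommand{\al}{\alpha}
\newcommand{\hs}{\hat\sigma}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\holim}{\operatorname*{holim}}
\newcommand{\stm}[2]{\medskip\par{\sc #1.} {\it #2}\medskip\par}

\title[Finite-order classes and embedding calculus]
{Finite-order cohomology of spaces of knots and the embedding calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Vassiliev and Sinha spectral sequences for the space of
non-compact knots in $\R^n$, $n\ge3$, are isomorphic, in all orders, on all
pages and with arbitrary coefficients. Every cohomology class of order $i$
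is induced from the stage $T_{i+1}$ of the Goodwillie--Weiss tower. For
$n=3$ it follows that this stage is the universal additive knot invariant of
order $i$ over the integers, as conjectured by Budney, Conant, Scannell and
Sinha. We also prove Vassiliev's multiplication conjecture for principal
symbols.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be the space of non-compact knots $\R^1\to\R^n$, $n\ge3$. It is the
complement of a discriminant $\Sigma$ in an affine space of maps. Vassiliev
\cite{V1} filtered a resolution of $\Sigma$ by closed sets
$\sigma_1\subset\sigma_2\subset\cdots$. Linking numbers with cycles in
$\sigma_i$ are the cohomology classes of {\it order} $\le i$. In \cite{V2} he
computed the resulting spectral sequence over $\Z$ in orders $\le3$. He also
showed that any finite-order class is described, modulo classes of lower
filtration, by a {\it symbol} on a finite-dimensional configuration space.

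Configuration spaces also enter through the embedding calculus of Goodwillie
and Weiss \cite{GW}. It provides maps $\ev_m:E\to T_m$, where $T_m$ is built
from configurations of at most $m$ points in $\R^n$, and a second spectral
sequence, due to Sinha \cite{S}. Budney, Conant, Scannell and Sinha
\cite{BCSS} conjectured that for $n=3$ the map $\pi_0\ev_{i+1}$ is the
universal additive invariant of order $\le i$ over $\Z$. The following is
known about the relation between the two theories.

Turchin \cite{T} identified the term $E_1$ of Vassiliev's sequence with the
term $E_2$ of Sinha's. Lambrechts, Turchin and Voli\'c \cite{LTV} proved that
for $n\ge4$ both sequences degenerate over $\Q$.

Moriya \cite{M} proved that for $n=3$ and over a field the two terms
$E_\infty$ are abstractly isomorphic, and deduced rational degeneration in
this dimension. He conjectured a compatibility with the maps to $H^*(E)$, and
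observed that it would identify the inverse limits of the two towers of
additive invariants. A computer calculation of Marino and Salvatore \cite{MS}
shows that for $n=3$ Sinha's sequence does not degenerate mod $2$. The
equivalence of the two sequences is recorded there as a conjecture.

Voli\'c \cite{Vo} showed that real invariants of order $i$ factor through
$T_{2i}$. Budney, Conant, Koytcheff and Sinha \cite{BCKS} proved that
$\pi_0\ev_{i+1}$ is an additive invariant of order $\le i$. Kosanovi\'c
\cite{Ko} proved that it is surjective. Using work of Boavida de Brito and
Horel \cite{BH}, she obtained its universality over $\Q$, over the $p$-adic
integers for $i\le p+1$, and over $\Z$ for $i\le6$.

Below we prove the following statements, for all orders and all coefficients.

\begin{enumerate}
\item For every $n\ge3$ the two spectral sequences come from equivalent
filtered complexes, and the equivalence respects the maps to $H^*(E)$
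(Theorem 1). Thus configuration spaces describe a finite-order class itself,
and not only its symbol.
\item For every $n\ge3$, any class of order $\le i$, of any dimension, is
induced from $T_{i+1}$ (Theorem 2).
\item The conjecture of \cite{BCSS} is true (Theorem 3).
\item The multiplication conjecture of \cite[\S\,5.5.2 and Problem 3]{V2} is
true (Theorem 4).
\end{enumerate}

No degeneration theorem is used. A point of $\sigma_i$ involves at most $2i$
points of the line, so it misses one of any $2i+1$ disjoint intervals. This
gives a closed cover of $\sigma_i$ by resolved discriminants of punctured
knots. For punctured knots the filtration by order turns out to be the
filtration by cohomological dimension. To descend from $T_{2i}$ to $T_{i+1}$
we vary $n$ and apply Weiss's orthogonal calculus \cite{W}. The idea of
combining the two calculi, and the corresponding description of the orthogonal
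tower of a configuration space, are due to Arone, Lambrechts and Voli\'c
\cite{ALV}.
\medskip

{\sc Notation.} Coefficients lie in an arbitrary abelian group $G$. We write
$C^*$ for singular cochains and $\bar H_*$ for Borel--Moore homology. For a
closed set $Z\subset\R^a$ we have
$\bar H_d(Z)\simeq H^{a-d}(\R^a,\R^a\sm Z)$. For a cochain complex $A$, the
subcomplex $\tau_{\le q}A$ consists of all cochains of dimension $<q$ and the
cocycles of dimension $q$.

\section{The discriminant and the cone over its resolution}

We first put Vassiliev's construction in a form that is strictly functorial
and does not depend on a finite-dimensional approximation.

\subsection{Chords and measures}

Let $\K$ be the affine Banach space of $C^1$-maps $f(t)=te_1+g(t)$ from $\R$
to $\R^n$ such that $g$ and $g'$ tend to $0$ at infinity. A {\it chord} is a
point of the half-plane $\Psi=\{(x,y)\mid x\le y\}$. For $z=(x,y)$ put
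$$\ell_z(f)=\frac{f(y)-f(x)}{y-x}\quad(x<y),\qquad
\ell_z(f)=f'(x)\quad(x=y).$$
Allowing $x,y=\pm\infty$, we compactify $\Psi$ to a triangle $\bar\Psi$. The
function $\ell$ extends continuously to $\bar\Psi\times\K$, with value $e_1$
at the infinite chords. A chord $z$ is {\it singular} for $f$ if
$\ell_z(f)=0$.

For a closed set $C\subset\R$ put $\Psi(C)=\Psi\cap C^2$. Let $\Sigma(C)$ be
the closed set of maps having a singular chord in $\Psi(C)$, and let
$E(C)=\K\sm\Sigma(C)$. We omit $C$ when $C=\R$. Smoothing and cutting off $g$
show that $E$ is weakly equivalent to the usual space of non-compact knots.

For a finite set $Z\subset\Psi$, let $\xi(Z)$ be the span of the $\ell_z$,
$z\in Z$, regarded as functionals on scalar functions. Its dimension is the
{\it rank} of $Z$. The set of all chords $z$ with $\ell_z\in\xi(Z)$ is called
a {\it configuration}. These are the $(A,b)$-configurations of \cite{V2}, and
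the rank is called complexity there. A set of rank $i$ has at most $2i$
endpoints and at most $i^2$ chords.

A {\it measure} will mean a finite, possibly empty, combination of chords with
positive weights. Its rank and its space $\xi$ are those of its support. Fix a
large integer $\kappa$; all ranks considered will be at most $\kappa$. Use the
coordinate $t/(1+|t|)$ on $[-\infty,\infty]$. A measure on $\bar\Psi$ with at
most $\kappa^2$ atoms is determined by its moments of degrees
$0,\dots,2\kappa^2$. The moments embed the space of such measures, with the
weak topology, as a closed cone in some $\R^N$.

Let $M_i(C)\subset\R^N$ be the set of measures on $\Psi(C)$ of rank $\le i$,
and put $B_i(C)=M_i(C)\sm M_{i-1}(C)$. If $\mu_a\to\mu$, then every atom of
$\mu$ is a limit of atoms of the $\mu_a$. So rank cannot increase in a limit,
and the spaces $\xi(\mu)$ form a vector bundle $\xi$ over $B_i(C)$. We denote
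by $G_\xi$ the group $G$ twisted by the orientation of $\xi\otimes\R^n$.

A chord close to infinity is independent of any given bounded set of chords.
Hence, inside the closure of $M_i(C)$, the set $B_i(C)$ is defined by the open
condition that the finite atoms have rank $\ge i$. In particular, it is
locally closed.

For a configuration $J$ of rank $i$, let $O(J)$ be the set of measures of rank
exactly $i$ supported in $J$. It is a union of open faces of an orthant. The
homology of the complexes of connected graphs gives
\cite[Propositions 1 and 2]{V2}
\begin{equation}\label{folk}
\bar H_*(O(J);\Z)\ \text{ is free and concentrated in dimension } i.
\end{equation}

\subsection{The main filtration}

Put
$$\hs_i(C)=\{(f,\mu)\in\K\times M_i(C)\mid
\ell_z(f)=0\text{ for all }z\in\supp\mu\}.$$
This set is closed in $\K\times\R^N$, since infinite chords are never
singular. Let $X_i(C)$ be its complement, and put
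$$F_i(C)=C^{*+N}(\K\times\R^N,\,X_i(C)),\qquad F_{-1}(C)=0.$$
These complexes increase with $i$ and with $C$. Over $E(C)$ the set
$\hs_i(C)$ is just $E(C)\times0$. Restrict a cochain to $E(C)\times\R^N$ and
take its slant product with a fixed fundamental cycle of $(\R^N,\R^N\sm0)$.
This defines a chain map
$$\lambda:F_i(C)\to C^*(E(C)),$$
natural in $i$ and $C$.

The choice of $\kappa$ is immaterial. If $\kappa$ is increased, then on the
old cone the new moments are continuous functions of the old ones. Extend
these functions to $\R^N$ and subtract them from the new coordinates. This
homeomorphism identifies the new pairs with the products of the old ones by
$(\R^a,\R^a\sm0)$. The suspension isomorphisms are natural in $i$ and $C$ and
compatible with $\lambda$.

Call a finite-dimensional affine subspace $\Gamma\subset\K$ {\it $i$-ample} if
its elements take arbitrary $1$-jets at any $2i$ points. For example,
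$$\Gamma_s=\{te_1+P(t)/(1+t^2)^s\mid P\in\R^n[t],\ \deg P<2s\}$$
is $i$-ample for $s\ge2i$. The spaces $\Gamma_s$ increase, and their union is
dense in $\K$: substitute $t=\tan(\theta/2)$ and approximate by trigonometric
polynomials. We write $\omega=\dim\Gamma$, and $Y|\Gamma$ for the part of a
set $Y\subset\K\times\R^N$ lying over $\Gamma$.

\stm{Lemma 1}{If $\Gamma$ is $i$-ample, then restriction to $\Gamma$ gives an
isomorphism $H^d(F_i(C))\simeq\bar H_{\omega-d}(\hs_i(C)|\Gamma)$, and
likewise for the quotients $F_i/F_j$. Moreover, naturally in $C$,
\begin{equation}\label{thom}
H^d(F_i(C)/F_{i-1}(C))\simeq\bar H_{ni-d}(B_i(C);G_\xi).
\end{equation}}

{\it Proof.} By the five lemma it suffices to treat $F_i/F_{i-1}$. Put
$Y=\hs_i(C)\sm\hs_{i-1}(C)$. Choose an open set $U\subset\R^N$ meeting the
closure of $M_i(C)$ exactly in $B_i(C)$. By excision, $F_i/F_{i-1}$ computes
the cohomology of $\K\times U$ modulo the complement of $Y$, shifted by $N$.

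Write $\K=\Gamma\oplus W$ with $W$ a closed linear subspace, and choose a
Euclidean metric on $\Gamma$. For $\mu\in B_i(C)$ and $w\in W$, let $a(\mu,w)$
be the shortest vector parallel to $\Gamma$ on which all $\ell_z$,
$z\in\supp\mu$, take the same values as on $w$. It exists by ampleness, and it
is continuous because $\xi$ is a vector bundle. By Tietze's theorem $a$
extends to $U\times W$, with $a(\mu,0)=0$. The homeomorphism
$$\K\times U\to\Gamma\times U\times W,\qquad
(f+w,\mu)\mapsto(f+a(\mu,w),\mu,w),$$
carries $Y$ onto $(Y|\Gamma)\times W$ and is the identity for $w=0$. This
proves the first statement. Finally, $Y|\Gamma$ is an affine bundle over
$B_i(C)$ with fibers of dimension $\omega-ni$, and (\ref{thom}) is its Thom
isomorphism. \quad$\Box$
\medskip

The pairs $(f,\mu)$ with $\mu$ of mass $1$ form Vassiliev's set $\sigma_i$,
see \cite[\S\S\,4.1, 4.2]{V2}. Thus $\hs_0=\K$ and
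$\hs_i\sm\hs_0=\sigma_i\times(0,\infty)$. A cycle in $\hs_i|\Gamma$ consists
of the cone over a cycle $\gamma$ in $\sigma_i|\Gamma$ and a chain in $\Gamma$
spanning the projection of $\gamma$. The map $\lambda$ restricts this chain to
$\Gamma\sm\Sigma$, so up to sign it gives the linking number with $\gamma$.

Therefore the spectral sequence with
$$E_1^{-i,q}=H^{q-i}(F_i/F_{i-1})$$
is Vassiliev's main spectral sequence, with the constants added in
$E_1^{0,0}$. The classes of {\it order $\le i$} are the elements of
$\lambda H^*(F_i)\subset H^*(E)$.

\subsection{Example: knot invariants in $\R^3$}

An invariant is {\it of type $\le i$} if, for every immersion whose
singularities are $j>i$ transverse double points, its alternating sum over the
$2^j$ resolutions vanishes. The next fact goes back to \cite{V1} and
\cite{BL}. We include a proof because we need it for arbitrary $G$.

\stm{Proposition 1}{For $n=3$, the group $\lambda H^0(F_i)$ consists exactly
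of the invariants of type $\le i$.}

{\it Proof.} We begin with a local calculation. Suppose that the singular
chords of $f\in\Gamma$ are $j$ transverse double points, and that $\Gamma$ is
transversal to this stratum. In suitable coordinates near $f$, the set
$\Sigma\cap\Gamma$ is given by $u_1\cdots u_j=0$. Over this neighborhood
$\hs_j$ is the product of $\R^{\omega-j}$ and the $j$ tripods
$$\{(u_a,w_a)\mid w_a\ge0,\ u_aw_a=0\}.$$
In a cycle on a tripod, the coefficient of the ray $w_a>0$ is, up to sign, the
difference of the coefficients of $u_a>0$ and $u_a<0$. Applying this $j$
times, we obtain:

\smallskip
$(*)$ {\it In an $\omega$-dimensional cycle $\gamma$, the coefficient of the
cell $w_1,\dots,w_j>0$ is, up to sign, the alternating sum of
$\lambda(\gamma)$ over the resolutions of $f$.}
\smallskip

If $j>i$, this cell is absent from $\hs_i$. So every element of
$\lambda H^0(F_i)$ is of type $\le i$.

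Conversely, let $v$ be of type $\le i$. There are finitely many chord diagrams
with at most $i$ chords, so invariants of type $\le i$ are determined by their
values on a fixed finite set of knot types. It is therefore enough to find an
element of $\lambda H^0(F_i)$ equal to $v$ on this set. Choose $s\ge2i$ such
that $\Gamma_s$ contains all these knot types, and take
$\kappa>\omega=\dim\Gamma_s$. Let $\Gamma=\Gamma_s+g$, where $g$ is a small
generic vector parallel to $\Gamma_{2\omega+2}$. This space is $i$-ample and
still contains our knot types. All sets below are semialgebraic.

Let $\J$ be a combinatorial type of configurations of rank $j\le\omega+1$ with
$\rho$ endpoints. Let $Y_\J$ be the set of pairs $(f,J)$, where $f\in\Gamma$
and $J$ is a configuration of type $\J$ whose chords are singular for $f$. Its
$3j$ equations are submersive in $g$. By Sard's theorem, for generic $g$ they
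are regular, and
$$\dim Y_\J=\omega+\rho-3j\le\omega-j.$$
Taking $j=\omega+1$, we see that the singular chords of any $f\in\Gamma$ have
rank $\le\omega$. So the fibers of $\hs_\omega$ over $\Sigma\cap\Gamma$ are
closed orthants of positive dimension. These have trivial Borel--Moore
homology, and stratifying the base shows that their union has too. Hence $v$
is represented on $\Gamma\sm\Sigma$ by a class
$\gamma\in\bar H_\omega(\hs_j|\Gamma)$ for some $j\le\omega$. Take the least
such $j$ and suppose that $j>i$.

The set $(\hs_j\sm\hs_{j-1})|\Gamma$ is the union of the pieces
$Y_\J\times O(J)$ over the types of rank $j$. By (\ref{folk}), such a piece
has no homology above dimension $\omega+\rho-2j$. The pieces with $\rho<2j$
form a closed subset with $\bar H_\omega=0$. So the restriction of $\gamma$ to
$\hs_j\sm\hs_{j-1}$ is determined by its coefficients at generic points of the
$\omega$-manifolds $Y_\J\times(0,\infty)^j$ with $\rho=2j$.

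At such a generic point $f$ has no other singular chords, by the dimension
formula for rank $j+1$. Its double points are transverse, because for generic
$g$ dependence of two tangent vectors has positive codimension in $Y_\J$.
Regularity of the equations then means that $\Gamma$ is transversal to the
stratum. By $(*)$ all these coefficients vanish. Thus $\gamma$ comes from
$\hs_{j-1}|\Gamma$, a contradiction. So $j\le i$, and Lemma 1 completes the
proof. \quad$\Box$

\section{Punctured knots and the main spectral sequence}

\subsection{The punctured knot model}

For a finite set $S\subset\{0,1,2,\dots\}$ put
$$C_S=\R\sm\bigcup_{a\in S}(2a,2a+1),\qquad E_S=E(C_S).$$
If $|S|=k+1\ge1$, then $C_S$ consists of two rays and $k$ segments. Let $D_S$
be the set of midpoints of these segments.

The extensions to $\R$ of a map defined on $C_S$ form a convex set, so $E_S$
is equivalent to the space of embeddings of $C_S$. Shrinking the segments and
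retracting the rays gives the standard weak equivalences
\begin{equation}\label{conf}
E_S\hookrightarrow E(D_S)\simeq
\operatorname{Conf}_k(\R^n)\times(S^{n-1})^k.
\end{equation}
The $m$-th stage of the Goodwillie--Weiss tower is
$$T_m=\holim_{\emptyset\ne S\subset\{0,\dots,m\}}E_S,$$
and $\ev_m$ is induced by the inclusions $E\subset E_S$; see \cite{S},
\cite{Ko}.

Suppose that a complex $A(C)$ depends covariantly on $C$. We denote by
$\Tot A(C_S)$ the total \v Cech complex $\bigoplus_{S\ne\emptyset}A(C_S)$, in
which the summand with $|S|=k+1$ stands in column $-k$. It has an augmentation
to $A(\R)$.

Sinha \cite{S} proved that the diagram $\{E_S\}$, $S\subset\{0,\dots,m\}$, is
weakly equivalent to the pullback of his $m$-truncated cosimplicial space of
configurations along a cofinal functor; see also \cite[\S\,2]{M}. So the
filtration of $\Tot C^*(E_S)$ by columns gives, from the second term on,
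Sinha's spectral sequence ${}^S\!E_r$. Put
$$L_i=\Tot\,\tau_{\le i(n-1)}C^*(E_S).$$

\stm{Theorem 1}{For any $n\ge3$, any $G$ and any $\kappa$, the filtered
complexes $F_0\subset\dots\subset F_\kappa$ and
$L_0\subset\dots\subset L_\kappa$ are joined by filtered quasi-isomorphisms
commuting with the maps to $C^*(E)$. They induce isomorphisms
$$E_r^{-i,q}\simeq{}^S\!E_{r(n-1)+1}^{\,q-ni,\ i(n-1)},
\qquad 1\le r\le\infty,$$
which take $d_r$ to $d_{r(n-1)+1}$. All other differentials $d_r$, $r\ge2$, of
Sinha's sequence vanish.}

The proof consists of three lemmas.

\subsection{A closed cover of the resolution}

\stm{Lemma 2}{The augmentation $\Tot F_i(C_S)\to F_i$ is a quasi-isomorphism.
The same holds if $S$ is restricted to subsets of $\{0,\dots,m\}$, for any
$m\ge2i$.}

{\it Proof.} A measure of rank $\le i$ has at most $2i$ endpoints, so they
miss one of the first $m+1$ holes. Therefore
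$$\hs_i=\bigcup_{a=0}^m\hs_i(C_{\{a\}}),\qquad
\hs_i(C_S)=\bigcap_{a\in S}\hs_i(C_{\{a\}}).$$
For finite $m$ the lemma is thus the Mayer--Vietoris theorem for cohomology
with supports in a finite union of closed sets. The first statement follows by
taking the direct limit over $m$. \quad$\Box$

\subsection{Shrinking the segments}

\stm{Lemma 3}{For $S\ne\emptyset$, the inclusion $F_i(D_S)\subset F_i(C_S)$ is
a quasi-isomorphism.}

{\it Proof.} By (\ref{thom}) and induction on $i$, it suffices to show that
$$B'=B_i(C_S)\sm B_i(D_S)$$
has trivial Borel--Moore homology with any local coefficients.

For $s\in[0,1]$ let $r_s$ contract each segment of $C_S$ towards its midpoint
with ratio $1-s$, and move each ray outwards by $s/(1-s)$. This is a
continuous homotopy of $C_S\cup\{\pm\infty\}$, so it acts continuously on
measures. For $s<1$ it is an increasing injection fixing $D_S$ and
$\pm\infty$. It then preserves rank, and we obtain a map
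$$h:B'\times[0,1)\to B',\qquad h(\mu,s)=r_s\mu.$$

This map is proper. Indeed, let $h(\mu_a,s_a)\to\nu\in B'$. The masses are
bounded, so a subsequence of $(\mu_a,s_a)$ converges to a pair $(\mu,s)$,
where $\mu$ is a measure on the closure of $\Psi(C_S)$ in $\bar\Psi$ and
$r_s\mu=\nu$. If $s=1$, then every atom of $\nu$ is infinite or lies in
$\Psi(D_S)$, which contradicts $\nu\in B'$. Hence $s<1$, and then
$r_s\mu\in B'$ implies $\mu\in B'$.

Since $h$ is the identity on $B'\times0$, the identity of $\bar H_*(B')$
factors through $\bar H_*(B'\times[0,1))$. The latter group is zero for every
local system. \quad$\Box$

\stm{Lemma 4}{Let $S\ne\emptyset$. Then $H^d(F_i(C_S))=0$ for $d>i(n-1)$, and
$\lambda:H^d(F_i(C_S))\to H^d(E_S)$ is an isomorphism for $d\le i(n-1)$.}

{\it Proof.} By Lemma 3 and (\ref{conf}) we may replace $C_S$ by the finite
set $D=D_S$. We may also assume that $\kappa$ is at least the rank of
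$\Psi(D)$. Let $\Gamma$ be $\kappa$-ample. Then $\Sigma(D)\cap\Gamma$ is a
finite arrangement of affine subspaces, with complement equivalent to $E(D)$.
Over each of its strata, $\hs_\kappa(D)$ is a product with a closed orthant of
positive dimension. Hence $\lambda$ is a quasi-isomorphism on $F_\kappa(D)$.

The space $B_j(D)$ is a finite disjoint union of sets $O(J)$, and $\xi$ is
constant on each of them. By (\ref{folk}) and (\ref{thom}), the cohomology of
$F_j(D)/F_{j-1}(D)$ lies in dimension $j(n-1)$. So $F_i(D)$ has cohomology
only in dimensions $\le i(n-1)$, and $F_\kappa(D)/F_i(D)$ only in dimensions
$\ge(i+1)(n-1)$. \quad$\Box$
\medskip

{\it Proof of Theorem 1.} Consider the maps
$$F_i\longleftarrow\Tot F_i(C_S)\longleftarrow
\Tot\,\tau_{\le i(n-1)}F_i(C_S)\stackrel{\lambda}{\longrightarrow}L_i.$$
The first is a quasi-isomorphism by Lemma 2, and the other two by Lemma 4.
They commute with increasing $i$ and with the maps to $C^*(E)$. They are also
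compatible with the suspension isomorphisms that increase $\kappa$. So the
main spectral sequence is that of the filtration $\{L_i\}$.

The filtration of $\Tot C^*(E_S)$ by all the subcomplexes
$\Tot\tau_{\le t}C^*(E_S)$ is the d\'ecalage of the filtration by columns. By
\cite[1.3.4]{D}, for $r\ge1$ its $r$-th term and differential are the
$(r+1)$-st term and differential of the column filtration. By (\ref{conf}),
the cohomology of $E_S$ lies in dimensions divisible by $n-1$. Thus only the
steps $t=i(n-1)$ contribute, and $r$ steps of $\{L_i\}$ are $r(n-1)$ steps of
the d\'ecalage. Finally, an element of total dimension $q-i$ in row $i(n-1)$
lies in column $q-ni$. \quad$\Box$
\medskip

{\sc Example.} For $n=3$ and $G=\Z/2$, the non-zero differential found in
\cite{MS} joins the bidegrees $(-9,10)$ and $(-6,8)$. By Theorem 1 it is dual
to $d_1:E_1^{-5,6}\to E_1^{-4,6}$. So it is the obstruction to extending a
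certain principal part of order $5$ to a one-dimensional class.

\section{Classes of order $i$ and the stage $T_{i+1}$}

\stm{Theorem 2}{For any $n\ge3$ and any $G$, every class of order $\le i$ in
$H^*(E)$ belongs to the image of $\ev_{i+1}^*:H^*(T_{i+1})\to H^*(E)$.}

\subsection{Varying the ambient space}

We use continuous functors $V\mapsto A(V)$ from finite-dimensional Euclidean
spaces and isometric embeddings to topological spaces. Such a functor is
{\it polynomial of degree $\le i$} if
$$A(V)\to\holim_{0\ne U\subset\R^{i+1}}A(V\oplus U)$$
is always an equivalence. This class of functors is closed under homotopy
limits. Weiss \cite{W} constructs a map $A\to\PP_iA$, natural in $A$, and
proves the following.

(a) If $A$ is polynomial of degree $\le i$, then $A\to\PP_iA$ is an
equivalence (Theorem 6.3).

(b) For any spectrum $\Theta$ and any $j\le i$, the functor
$V\mapsto\Omega^\infty(\Theta\wedge S^{\R^j\otimes V})$ is polynomial of
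degree $\le i$ (Example 5.7 and Proposition 5.4).

(c) If $A(V)\to A'(V)$ is $((i+1)\dim V-c)$-connected for all $V$ and some
constant $c$, then $\PP_iA\to\PP_iA'$ is an equivalence (Lemma e.3 of the
erratum, iterated).

We also need the convergence theorem of Goodwillie, Klein and Weiss \cite{GW},
\cite{GK}:

(d) For $n\ge4$ the map $\ev_m$ is $m(n-3)$-connected.
\medskip

Let $Q_i(C)$ be the suspension spectrum of the mapping cone of
$X_i(C)\subset\K\times\R^N$, desuspended $N$ times. Its cohomology is
$H^*(F_i(C))$. The map $\lambda$ is induced by a map of spectra
$\Sigma^\infty E(C)_+\to Q_i(C)$, with adjoint
$$\Lambda:E(C)\to\Omega^\infty Q_i(C).$$
Now replace $\R^n$ by $\R^n\oplus V$ throughout. The sets of measures do not
change. So $E(C)$, $T_m$ and $Q_i(C)$ become continuous functors of $V$, and
$\Lambda$ is natural in $V$ and $C$.

\stm{Lemma 5}{For $S\ne\emptyset$, the functor $\Omega^\infty Q_i(C_S)$ is
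polynomial of degree $\le i$.}

{\it Proof.} Our spectra are bounded below. So Lemma 3, which holds for all
$G$, shows that $Q_i(C_S)\to Q_i(D)$ is an equivalence, where $D=D_S$.

The fiber of $Q_j(D)\to Q_{j-1}(D)$ is the $N$-fold desuspension of the
mapping cone of $X_j(D)\subset X_{j-1}(D)$. By excision, this pair can be
replaced by the disjoint union of the pairs
$$(\K,\K\sm\chi(J))\times(U_J,U_J\sm O(J)).$$
Here $J$ runs over the configurations of rank $j$ in $\Psi(D)$, and $\chi(J)$
is the space of maps for which all chords of $J$ are singular. The $U_J$ are
disjoint neighborhoods of the sets $O(J)$ inside the set $U$ from the proof of
Lemma 1; they do not depend on $V$.

Choose a basis $\ell_{z_1},\dots,\ell_{z_j}$ of $\xi(J)$. It maps the first
factor, naturally in $V$, by a homotopy equivalence to the pair formed by
$(\R^n\oplus V)^j$ and the complement of its origin. Thus the fiber is
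naturally equivalent to $\Theta_j\wedge S^{\R^j\otimes V}$, with $\Theta_j$
independent of $V$. So $\Omega^\infty Q_j(D)$ is the homotopy fiber of a map
from $\Omega^\infty Q_{j-1}(D)$ to a functor equivalent to
$\Omega^\infty(\Sigma\Theta_j\wedge S^{\R^j\otimes V})$. The lemma follows
from (b) by induction on $j\le i$. \quad$\Box$
\medskip

{\it Proof of Theorem 2.} Classes of order $0$ are constants, so let $i\ge1$.
Put $m=2i\ge i+1$. By Lemma 2, the cube of spectra $Q_i(C_S)$,
$S\subset\{0,\dots,m\}$, has acyclic total cofiber. Hence it is homotopy
cocartesian and, being a cube of spectra, homotopy cartesian. We obtain a
commutative square of functors of $V$,
$$\begin{array}{ccc}
E&\stackrel{\ev_m}{\longrightarrow}&T_m\\[2pt]
{\scriptstyle\Lambda}\big\downarrow&&\big\downarrow\\[2pt]
\Omega^\infty Q_i&\stackrel{\simeq}{\longrightarrow}&A,
\end{array}
\qquad\quad
A=\holim_{\emptyset\ne S\subset\{0,\dots,m\}}\Omega^\infty Q_i(C_S).$$
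By Lemma 5 and (a), the map $A\to\PP_iA$ is an equivalence.

For $V\ne0$, statement (d) shows that the projection $T_m\to T_{i+1}$ is at
least $(i+1)\dim V$-connected. So (c) applies with $c=1$; for $V=0$ it then
imposes no condition. We get a commutative diagram
$$\begin{array}{ccccc}
T_{i+1}&\longleftarrow&T_m&\longrightarrow&A\\[2pt]
\big\downarrow&&\big\downarrow&&\ \ \big\downarrow{\scriptstyle\simeq}\\[2pt]
\PP_iT_{i+1}&\stackrel{\simeq}{\longleftarrow}&\PP_iT_m&
\longrightarrow&\PP_iA.
\end{array}$$
Evaluate both diagrams at $V=0$. They show that, in the weak homotopy
category, $\Lambda$ factors through $\ev_{i+1}$. By adjunction,
$\Sigma^\infty E_+\to Q_i$ factors through $\Sigma^\infty(T_{i+1})_+$.
Therefore $\lambda:H^*(F_i)\to H^*(E)$ factors through $\ev_{i+1}^*$.
\quad$\Box$

\subsection{The universal additive invariant}

Let $n=3$. Two knots are {\it $C_k$-equivalent} if they are related by
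isotopies and surgeries on simple tree claspers of degree $k$. We use the
following known results.

(e) Two knots are $C_{i+1}$-equivalent if and only if all invariants of type
$\le i$, with values in all abelian groups, agree on them. The quotient
$\pi_0E/C_{i+1}$ is an abelian group under connected sum, and the projection
to it is the universal additive invariant of type $\le i$ (Goussarov \cite{G},
Habiro \cite[\S\,6]{H}).

(f) The set $\pi_0T_{i+1}$ is an abelian group, and $\pi_0\ev_{i+1}$ is
additive and constant on $C_{i+1}$-equivalence classes \cite{BCKS}, \cite{Ko}.
It is surjective \cite{Ko}.

\stm{Theorem 3}{Two knots in $\R^3$ have the same image in $\pi_0T_{i+1}$ if
and only if all invariants of type $\le i$, with values in all abelian groups,
agree on them. The map
$$\pi_0\ev_{i+1}:\pi_0E/C_{i+1}\to\pi_0T_{i+1}$$
is an isomorphism of groups. Thus, for every $i$, $\pi_0\ev_{i+1}$ is the
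universal additive invariant of type $\le i$ over $\Z$.}

{\it Proof.} Suppose that two knots have the same image. By Proposition 1 and
Theorem 2, every invariant of type $\le i$ is induced from a function on
$\pi_0T_{i+1}$, so it takes the same value on both knots. By (e) they are
$C_{i+1}$-equivalent. This proves injectivity, and the remaining statements
follow from (e) and (f). \quad$\Box$
\medskip

{\sc Remark.} The index $i+1$ in Theorem 2 cannot be lowered for $n=3$ and
$i\ge2$. Indeed, $C_{i+1}$-equivalence is then strictly finer than
$C_i$-equivalence. So by (e) and (f) some invariant of order $i$ is not
induced from $T_i$.

\section{Multiplication}

Let again $n\ge3$ be arbitrary, and let $G$ be a commutative ring.

\subsection{The reversed filtration and symbols}

The support of a measure has a unique finest partition for which $\xi$ is the
direct sum of the spaces $\xi$ of the parts. We call these parts {\it blocks}.
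A block is either a single chord or a maximal two-connected subgraph of the
graph formed by the non-diagonal chords. The {\it multiindex}
$A=(a_1,\dots,a_{\#A})$ of the measure is the unordered list of the ranks of
its blocks, each increased by $1$. Let $B(A)$ be the set of measures with
multiindex $A$.

Let $\hs_{i,\al}$ be the union of $\hs_{i-1}$ and all points of $\hs_i$ whose
measure has at least $i-\al$ blocks. It is closed, because in a limit that
preserves rank the blocks can split but cannot merge. By
\cite[Theorem 3 and Corollary 2]{V2}, these sets define Vassiliev's reversed
filtration: in the notation of that paper,
$\hs_{i,\al}\sm\hs_{i-1}=\Phi_\al\times(0,\infty)$, and the part over $B(A)$
is $S(A)\times(0,\infty)$.

A $d$-dimensional {\it cycle of bi-order $(i,\al)$} is a class $u$ in the
$(d+N)$-th cohomology of $\K\times\R^N$ with supports in $\hs_{i,\al}$. It
defines a class $\lambda(u)\in H^d(E)$. If $A$ has rank $i$ and $\#A=i-\al$,
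then the part of $\hs_{i,\al}$ over $B(A)$ is open. Restricting $u$ to it and
applying the Thom isomorphism, as in Lemma 1, we get the {\it symbol}
$$s(A,u)\in\bar H_{ni-d}(B(A);G_\xi).$$
In \cite[\S\,5.4]{V2} this class is rewritten, by Poincar\'e duality, as a
twisted cohomology class of the configuration space over which $B(A)$ is
fibered. We keep the homological form.

For $A=A'\cup A''$, let $B(A',A'')\subset B(A')\times B(A'')$ be the open set
of pairs with $\xi(\mu')\cap\xi(\mu'')=0$. Addition of measures is a finite
covering
$$p:B(A',A'')\to B(A),$$
whose sheets are the ways of distributing the blocks between $\mu'$ and
$\mu''$. The bundle $p^*\xi$ is the sum of the two bundles $\xi$. So we have a
natural product
$$s'*s''=p_*\bigl((s'\times s'')|_{B(A',A'')}\bigr).$$

\subsection{The product formula}

\stm{Theorem 4}{Let $u'$ and $u''$ be cycles of bi-orders $(i',\al')$ and
$(i'',\al'')$. There is a cycle $u$ of bi-order
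$(i,\al)=(i'+i'',\al'+\al'')$ such that
$\lambda(u)=\lambda(u')\smile\lambda(u'')$ and
$$s(A,u)=\pm\sum_{A'\cup A''=A}s(A',u')*s(A'',u'').$$
The sum is over multiindices $A'$, $A''$ of ranks $i'$, $i''$ with $i'-\al'$
and $i''-\al''$ entries respectively. The sign depends only on $n$, the orders
and the dimensions.}

For knot invariants in $\R^3$ this is \cite[Theorem 4 and Corollary 4]{V2}.
\medskip

{\it Proof.} Take $\kappa\ge i$. Pull $u'$ and $u''$ back to
$\K\times\R^N\times\R^N$. Their cup product is supported in
$$Z=\{(f,\mu',\mu'')\mid(f,\mu')\in\hs_{i',\al'},\
(f,\mu'')\in\hs_{i'',\al''}\}.$$
Consider the projection $p(f,\mu',\mu'')=(f,\mu'+\mu'')$, with fiber $\R^N$.
Moments are additive, so on $Z$ it is addition of measures. It is proper on
$Z$, since the mass of the sum bounds the masses of both summands.

The rank of $\mu'+\mu''$ is at most $i$. If it equals $i$, then $\mu'$ and
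$\mu''$ have ranks $i'$ and $i''$, and their spaces $\xi$ are independent. In
that case the blocks of the sum are those of $\mu'$ together with those of
$\mu''$. Hence $p(Z)\subset\hs_{i,\al}$. Moreover, for $\#A=i-\al$ the part of
$Z$ mapping to $B(A)$ is exactly the part over the sets $B(A',A'')$ listed in
the theorem.

Define $u=\pm p_!(u'\smile u'')$ by integration over the fiber. Over $E$ the
set $Z$ is $E\times0\times0$. So, with the appropriate sign,
$\lambda(u)=\lambda(u')\smile\lambda(u'')$.

To find the symbol, restrict to an $i$-ample $\Gamma$ and pass to Borel--Moore
homology. The cup product becomes the intersection of $u'\times u''$ with the
diagonal of $\Gamma\times\Gamma$, and $p_!$ becomes the proper direct image.
Over $B(A')\times B(A'')$, the class $u'\times u''$ is the Thom image of
$s(A',u')\times s(A'',u'')$ in the product of two affine bundles. Over
$B(A',A'')$, the fibers of these two bundles meet transversally in $\Gamma$,
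and their intersection is the fiber over $\mu'+\mu''$. So the intersection
with the diagonal is the Thom image of the same class in the pullback of the
affine bundle over $B(A)$. Applying $p_*$ and summing over $(A',A'')$ gives
the formula. \quad$\Box$

\section{Two problems}

The results above do not settle the following questions.
\medskip

{\sc Problem 1.} Does the main spectral sequence degenerate over $\Z$? In
particular, does every integral weight system come from an integer-valued
invariant? By Theorem 1 this is now a question about cochains of configuration
spaces, in every dimension $n$.
\medskip

{\sc Problem 2.} For $n=3$, is the map $\varinjlim H^d(F_i)\to H^d(E)$
injective when $d>0$?

\begin{thebibliography}{99}

\bibitem{ALV} G.~Arone, P.~Lambrechts, I.~Voli\'c, {\it Calculus of functors,
operad formality, and rational homology of embedding spaces}, Acta Math. 199
(2007), 153--198.

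\bibitem{BL} J.~Birman, X.-S.~Lin, {\it Knot polynomials and Vassiliev's
invariants}, Invent. Math. 111 (1993), 225--270.

\bibitem{BH} P.~Boavida de Brito, G.~Horel, {\it Galois symmetries of knot
spaces}, Compos. Math. 157 (2021), 997--1021.

\bibitem{BCKS} R.~Budney, J.~Conant, R.~Koytcheff, D.~Sinha, {\it Embedding
calculus knot invariants are of finite type}, Algebr. Geom. Topol. 17 (2017),
1701--1742.

\bibitem{BCSS} R.~Budney, J.~Conant, K.~Scannell, D.~Sinha, {\it New
perspectives on self-linking}, Adv. Math. 191 (2005), 78--113.

\bibitem{D} P.~Deligne, {\it Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40
(1971), 5--57.

\bibitem{GK} T.~Goodwillie, J.~Klein, {\it Multiple disjunction for spaces of
smooth embeddings}, J. Topol. 8 (2015), 651--674.

\bibitem{GW} T.~Goodwillie, M.~Weiss, {\it Embeddings from the point of view
of immersion theory, II}, Geom. Topol. 3 (1999), 103--118.

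\bibitem{G} M.~Goussarov, {\it Variations of knotted graphs. The geometric
technique of $n$-equivalence}, St. Petersburg Math. J. 12 (2001), 569--604.

\bibitem{H} K.~Habiro, {\it Claspers and finite type invariants of links},
Geom. Topol. 4 (2000), 1--83.

\bibitem{Ko} D.~Kosanovi\'c, {\it Embedding calculus and grope cobordism of
knots}, Adv. Math. 451 (2024); arXiv:2010.05120.

\bibitem{LTV} P.~Lambrechts, V.~Turchin, I.~Voli\'c, {\it The rational
homology of spaces of long knots in codimension $>2$}, Geom. Topol. 14 (2010),
2151--2187.

\bibitem{MS} A.~Marino, P.~Salvatore, {\it Non collapse of the Sinha spectral
sequence for knots in $\R^3$}, arXiv:2504.16785.

\bibitem{M} S.~Moriya, {\it Embedding calculus and Vassiliev spectral
sequence}, arXiv:2509.23766.

\bibitem{S} D.~Sinha, {\it The topology of spaces of knots: cosimplicial
models}, Amer. J. Math. 131 (2009), 945--980.

\bibitem{T} V.~Turchin (Tourtchine), {\it On the other side of the bialgebra
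of chord diagrams}, J. Knot Theory Ramifications 16 (2007), 575--629.

\bibitem{V1} V.~A.~Vassiliev, {\it Cohomology of knot spaces}, in: Theory of
Singularities and its Applications, Adv. Soviet Math. 1, AMS, 1990, 23--69.

\bibitem{V2} V.~A.~Vassiliev, {\it Topology of two-connected graphs and
homology of spaces of knots}, arXiv:math/9707212.

\bibitem{Vo} I.~Voli\'c, {\it Finite type knot invariants and the calculus of
functors}, Compos. Math. 142 (2006), 222--250.

\bibitem{W} M.~Weiss, {\it Orthogonal calculus}, Trans. Amer. Math. Soc. 347
(1995), 3743--3796; erratum, ibid. 350 (1998), 851--855.

\end{thebibliography}

\end{document}
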